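# The isoperimetric problem in a Euclidean slab: dimension nine and above

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pedrosa and Ritoré proved in 1999 that isoperimetric regions in a slab of dimension at most 8 are half-balls or cylinders, and that unduloids occur in dimensions at least 10. Dimension 9 was left open. We prove that unduloids never minimize in dimension 9. In every higher dimension we determine the phase diagram and the exact number of minimizers of each volume. In dimensions at least 12, a cylinder is isoperimetric if and only if it is stable.

## 1. Introduction

Let $n\ge2$. We minimize the relative perimeter $\operatorname{Per}$ among subsets of $\mathbb R^n\times[0,1]$ of given volume $v$. Minimizers are counted up to null sets and isometries of the slab. An *unduloid* will mean the region bounded by half a period of a Delaunay unduloid, meeting both walls orthogonally. We write $\omega_n$ for the volume of the unit $n$-ball.

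### Known results

We use two geometric facts.

**(F1)** (Pedrosa–Ritoré [PR]) Minimizers exist for every volume. Each is a half-ball of radius at most 1 centred on a wall, a cylinder $B_r^n\times[0,1]$, or an unduloid.

**(F2)** (Plateau–Rayleigh; see [LXX]) A cylinder is stable if and only if its radius is at least $r_0=\sqrt{n-1}/\pi$. We put $v_0=\omega_nr_0^n$.

Athanassenas [At] and Vogel [Vo] showed that unduloids are unstable for $n=2$. Pedrosa and Ritoré extended this to $n\le7$, and showed that some unduloid minimizes when $n\ge9$. The case $n=8$ is still listed as open in [Br] (2026). Unduloids close to a cylinder are stable exactly when $n\ge11$ [H1, LXX].

The global picture for $n\ge8$ has been known only numerically, from the work of Miyamoto–Maeda [MM], Hartley [H2] and Koiso–Miyamoto [KM]. Their computations predict the phase diagrams proved below. They also find stable unduloids for $n=8$, so a second-variation argument alone should not settle that case.

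### New results

**Theorem 1.** In $\mathbb R^8\times[0,1]$, every unduloid has larger perimeter than the cylinder of the same volume. Put $v_*=\omega_8r_*^8$, where $r_*=\frac{35}{16}(\frac89)^8$. The minimizers are exactly the half-balls of volume $v\le v_*$ and the cylinders of volume $v\ge v_*$.

**Theorem 2.** Let $n\ge9$. There are volumes $0<v_1<\omega_{n+1}/2<v_2$ with the following properties.

1. For $v\notin\{v_1,v_2\}$ the minimizer is unique. It is a half-ball for $v<v_1$, an unduloid for $v_1<v<v_2$, and a cylinder for $v>v_2$.
2. At $v_1$ there are exactly two minimizers, a half-ball and an unduloid.
3. If $n=9,10$, then $v_2>v_0$. At $v_2$ there are exactly two minimizers, an unduloid and a cylinder.
4. If $n\ge11$, then $v_2=v_0$, and the cylinder is the only minimizer at $v_2$.

**Theorem 3.** Follow the unduloids from the cylinder to the half-ball.

1. For every $n\ge2$, if they are scaled to have fixed mean curvature, their volume strictly increases.
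2. If they are scaled to lie in the unit slab, their volume has exactly two critical points for $n=9,10$: a maximum, then a minimum. For $n\ge11$ it has exactly one, a minimum. All these critical points are nondegenerate.

Theorem 3(1) is a conjecture of Hartley [H2, §2], and part (2) proves his nondegeneracy conjecture for $n\ge9$.

### Method

We follow the strategy of Agostinho, Correia and Tavares [ACT] for the nonlinear Schrödinger equation on the $\mathcal T$-graph. They encode solutions by a phase-plane *length function*, and deduce multiplicity of constrained minimizers from the non-monotonicity of the mass along the solution curve. Here volume replaces mass.

Our length function need not be monotone, so a further tool is required. We show that its derivative is the convolution exponential of an elementary function (Proposition 4). No numerical integration is used: the decimal constants come from evaluating elementary functions at specified points.

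## 2. The length function

Throughout,
$$a=\frac1n,\qquad b=1-a,\qquad \varepsilon=\frac1{n-1}=\frac1b-1 .$$

Scale an unduloid so that its principal curvatures sum to $n$. Its radius $u$ and slope angle $\theta$ satisfy
$$u^{n-1}(\cos\theta-u)=E,\qquad 0<E<E_*:=ab^{n-1}.$$
Put $c=u+Eu^{1-n}$. Integrating over $\{u>0:c<1\}$, define
$$L=\int\frac{c\,du}{\sqrt{1-c^2}},\quad A=\int\frac{u^{n-1}du}{\sqrt{1-c^2}},\quad V=\int\frac{u^nc\,du}{\sqrt{1-c^2}},\quad J=\int u^{n-1}\sqrt{1-c^2}\,du .$$
The half period is $L$. After rescaling to the unit slab,
$$\operatorname{Per}=n\omega_nA/L^n,\qquad v=\omega_nV/L^{n+1}.$$

Directly, $A=V+EL+J$ and $dJ/dE=-L$. Integrating $d(u^n\sqrt{1-c^2})$ gives
$$V=nJ+(n-1)EL,\qquad A=(n+1)J+nEL. \tag{1}$$
Hence $dA=dV+E\,dL$ and $nA-EL=(n+1)V$. It follows that
$$d\log\operatorname{Per}=m\,d\log v,\qquad m=\frac VA=\frac{n-1+q}{n+q},\qquad q:=\frac J{J+EL}. \tag{2}$$

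We parametrize the unduloids by $x\in(0,\infty)$, where
$$E=E_*e^{-nx},\qquad h:=nx .$$
Primes on these quantities denote $x$-derivatives. Thus $J'=nEL$, and (1) gives
$$V'=E\big(nL+(n-1)L'\big),\qquad \frac{v'}v=\frac{nEL}V(1-\Psi), \tag{3}$$
where
$$\Psi=\ell U,\qquad \ell=\frac{L'}L,\qquad U=n-1+\frac{(n+1)J}{EL}.$$

### A formula for $L$

Let $*$ denote convolution on $[0,\infty)$, and put
$$\operatorname{Exp}f=\sum_{j\ge1}\frac{f^{*j}}{j!}.$$
For continuous $f$, the following properties hold term by term.

- $e^{\gamma x}\operatorname{Exp}f=\operatorname{Exp}(e^{\gamma x}f)$ and $\int_0^x|f^{*j}|\le(\int_0^x|f|)^j$.
- $x\operatorname{Exp}f=xf+(xf)*\operatorname{Exp}f$.
- If $f\ge0$ on $[0,x]$, then $\operatorname{Exp}f\ge f$ there. If $f$ is also nondecreasing there, so is $\operatorname{Exp}f$.
- If $f$ is bounded, then $1+\widehat{\operatorname{Exp}f}=\exp\hat f$, where the hat denotes the Laplace transform.

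The second identity is Steutel's equation from the theory of infinitely divisible laws. Differentiating it, as we do in §4.3, is a standard device in that theory [SH].

Define
$$B(t)=\frac1{e^t-1}-\frac1t+\frac12,\qquad k(x)=\frac1{e^x(1+e^x)},\qquad d(x)=\frac1{e^x-1}-\frac1{e^{x/b}-1},$$
and define $\lambda$ by
$$x\lambda(x)=B(nx)+B(x/b)-B(x)+k(x)-\frac12=\frac1{e^{nx}-1}+k(x)-d(x). \tag{4}$$

**Proposition 4.** Let $L_0=\pi\sqrt{ab}$ and $N=\operatorname{Exp}\lambda$. Then
$$L(x)=L_0\Big(1+\int_0^xN\Big),\qquad L(\infty)=1,\qquad \int_0^\infty\lambda=-\log L_0 .$$
Moreover, $q$ increases strictly from 0 to 1.

*Proof.* Write $\sqrt{1-c^2}=\int_0^{\arccos c}\cos\theta\,d\theta$ and substitute $u=y\cos\theta$. This gives
$$J=\iint_{\{y^{n-1}(1-y)\cos^n\theta>E\}}y^{n-1}\cos^{n+1}\theta\,dy\,d\theta, \tag{5}$$
with $0<y<1$ and $0<\theta<\pi/2$. Since $L=-dJ/dE$, for $s>0$ we have
$$\int_0^{E_*}E^{s-1}L\,dE=\int_0^1y^{(n-1)s}(1-y)^{s-1}dy\int_0^{\pi/2}\cos^{ns+1}\theta\,d\theta .$$
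Taking $s=az$ yields
$$z\hat L(z)=\frac{\Gamma(az+1)\Gamma(bz+1)}{(a^ab^b)^z\,\Gamma(z+1)}\cdot\frac{2^z\,\Gamma(z/2+1)^2}{\Gamma(z+2)}. \tag{6}$$

Binet's formula states that $\Gamma(s+1)=\sqrt{2\pi s}\,(s/e)^se^{\mu(s)}$, with $\mu(s)=\int_0^\infty e^{-st}B(t)\,dt/t$. Therefore
$$z\hat L(z)=L_0\,\frac z{z+1}\exp\big(\mu(az)+\mu(bz)+2\mu(z/2)-2\mu(z)\big).$$
Now $\log(1+1/z)$ is the Laplace transform of $(1-e^{-x})/x$, and $2B(2x)-B(x)-1+e^{-x}=k(x)-\frac12$. Hence
$$z\hat L=L_0\exp\hat\lambda=L_0(1+\hat N),$$
which proves the formula for $L$. Both $\lambda$ and $N$ are integrable, and (6) tends to 1 as $z\to0$. This gives the other two identities.

The domain in (5) is convex in $(x,y,\theta)$, and the integrand is log-concave. By Prékopa's theorem that marginals of log-concave functions are log-concave [Pr], $J'/J=nEL/J$ is nonincreasing. So $q$ is nondecreasing, with limits 0 and 1. Finally, $\lambda$ is holomorphic in a strip about the real axis, and hence so is $N$. Thus $q$ is analytic, and therefore strictly increasing. ∎

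**Proof of Theorem 3(1).** Put $f=\lambda+(1-e^{-x/b})/x$. Comparing Laplace transforms gives $L'+L/b=L_0\operatorname{Exp}f$. Since $B$ is positive and increasing, (4) gives
$$xf\ge k+\tfrac12-e^{-x}=\tfrac12\tanh(x/2)>0 .$$
By (3), $V'=(n-1)E(L'+L/b)>0$. ∎

### Elementary bounds

The function $2B(2t)=\coth t-1/t$ is the Langevin function. So $B$ is increasing and concave, with $B(t)\le\min(t/12,1/2)$. The expansion $B(t)/t=\sum_{j\ge1}2/(t^2+4\pi^2j^2)$ gives
$$\frac{B(t)}t\ge\frac1{12}-\frac{t^2}{720},\qquad -\frac t{360}\le\Big(\frac{B(t)}t\Big)'\le0 . \tag{7}$$
Two convergents of Lambert's continued fraction for $\coth$ give
$$\frac5{60+t^2}\le\frac{B(t)}t\le\frac{140+t^2}{1680+40t^2}. \tag{8}$$

Write
$$\lambda=\frac{B(nx)}x+\rho_1+\rho_2,\qquad \rho_1=\frac{k-1/2}x,\qquad \rho_2=\frac{B(x/b)-B(x)}x .$$
The function $k=e^{-x}-\frac12+\frac12\tanh\frac x2$ is convex, so $\rho_1$ increases from $-3/4$. The alternating Taylor bounds for $e^{-x}$ and $\tanh$, and the concavity of $B$, give
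$$0\le\rho_1+\frac34-\frac x2+\frac{3x^2}{16}\le\frac{x^3}{24}\quad(x\le1),\qquad 0\le\rho_2\le\frac{\varepsilon B(x)}x\le\frac\varepsilon{12}. \tag{9}$$

Finally, put $S(t)=(t/\sinh t)^2$. This function is decreasing, and $S(t)\ge1-t^2/3$. Since $x\,d(x)=\int_b^1S(\frac x{2r})\,dr$,
$$aS\Big(\frac x{2b}\Big)\le x\,d(x)\le aS\Big(\frac x2\Big). \tag{10}$$

### Half-balls against cylinders

The following comparison is from [PR]. A half-ball of radius $R$ has perimeter $(n+1)v/R$, and a cylinder of radius $r$ has perimeter $nv/r$. At equal volume, the half-ball is strictly better exactly when
$$R<R_n:=\frac1{I_n}\Big(\frac n{n+1}\Big)^n,\qquad I_n=\int_0^1(1-s^2)^{n/2}ds, \tag{11}$$
and the two tie exactly when $R=R_n$.

We have $R_8=\frac{315}{128}(\frac89)^8<1$. For $n\ge9$ we have $R_n>1$, because $I_9=63\pi/512$, $I_{10}=256/693$, and $I_n\le I_{11}=231\pi/2048<1/e$ for $n\ge11$.

## 3. Dimension nine

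In this section $n=8$.

**Lemma 5.**

1. On $[0,0.2]$, $-\frac1{12}\le\lambda\le\frac14(x-0.2)-0.001$.
2. On $[0,0.7]$, $\lambda\le\frac1{75}$.
3. On $[0.7,\infty)$, $\lambda<0$.

*Proof.* By (7) and (9), $\lambda\ge-\frac1{12}+\frac x2-0.9x^2$ for $x\le1$. This gives the lower bound in (1).

By (8) and (9), for $x\le0.7$,
$$\lambda\le\bar\lambda:=-\frac1{14}+\frac x2-0.158x^2-\frac{224x^2}{15(21+32x^2)} .$$
For $x\le0.2$ we have $\bar\lambda\le-\frac1{14}+\frac x2-0.8x^2$. Since $\frac x4-0.8x^2<0.02$, the upper bound in (1) follows.

For (2), comparison of coefficients gives
$$
\begin{aligned}
(21+32x^2)\big(\tfrac1{75}-\bar\lambda\big)&\ge1.78-10.5x+20.96x^2-16x^3+5x^4\\
&\ge1.78\Big(1-\tfrac{525}{178}x+\tfrac{32}{21}x^2\Big)^2 .
\end{aligned}
$$

For (3), put $t=8x/7$. By (4) and (10), it suffices to prove
$$\frac x{S(t/2)}\Big(\frac1{e^{8x}-1}+k(x)\Big)<\frac18 . \tag{12}$$
At $x=0.7$, the product of $x$ and the bracket is less than $0.118$, while $S(0.4)/8>0.1183$. So (12) holds there.

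For $x\ge0.7$, the logarithmic derivative of $x/S(t/2)$ is
$$\frac87+\frac1x\Big(\frac{2t}{e^t-1}-1\Big)\le\frac87+\frac{0.31}{0.7}<1.6 .$$
The two terms in the bracket of (12) have logarithmic derivatives at most $-8$ and $-1-1/(1+e^{-x})<-1.6$. So the left side of (12) decreases. ∎

**Proof of Theorem 1.** The ratio of the perimeter of the unduloid to that of the cylinder of equal volume has eighth power $A^8/(LV^7)$. By (1),
$$\log\frac{A^8}{LV^7}=\log(1-\eta)+Q(q), \tag{13}$$
where
$$1-\eta=\frac{J+EL}{E_*L},\qquad Q(q)=8\log\Big(1+\frac q8\Big)-7\log\Big(1+\frac q7\Big).$$
We show that (13) is positive.

Since $Q'(q)=q/((7+q)(8+q))$, the quotient $Q(q)/q^2$ decreases. Hence
$$Q(q)\ge Q(1)q^2>0.0075\,q^2 .$$
Next, $J+EL-E_*L$ vanishes at $x=0$ and has derivative $-(E_*-E)L'$. Therefore
$$\eta=\frac{L_0}L\int_0^x(1-e^{-8s})N(s)\,ds,\qquad q=1-\frac{e^{-8x}}{1-\eta}. \tag{14}$$

Suppose first that $x\le0.2$. By Lemma 5(1),
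$$|N-\lambda|\le\sum_{j\ge2}\frac{12^{-j}(0.2)^{j-1}}{j!\,(j-1)!}<0.001\quad\text{on }[0,0.2].$$
So $N<0$ there. Thus $\eta<0$, and (13) is positive.

For larger $x$ we use $L^1$ bounds. Lemma 5 gives $\int_0^\infty\lambda_+\le1/150$. By Proposition 4,
$$\|\lambda\|_1=2\int_0^\infty\lambda_++\log\frac{\pi\sqrt7}8<0.052 .$$
Consequently
$$\|N-\lambda\|_1\le e^{0.052}-1.052<0.0014,\qquad L/L_0\ge2-e^{0.052}>0.946 .$$
Also
$$\int_0^{0.2}(1-e^{-8s})\frac{s-0.2}4\,ds=\frac1{800}-\frac{1-e^{-1.6}}{256}<-0.0018 .$$
So for $x\ge0.2$, the integral in (14) is at most
$$-0.0004+\frac{\min(x,0.7)-0.2}{75}.$$

- If $0.2\le x\le0.5$, then $\eta<0.004$, and hence $q>0.79$. So $Q(q)>0.0046>-\log0.996$.
- If $x\ge0.5$, then $\eta<0.007$, and hence $q>0.98$. So $Q(q)>0.0072>-\log0.993$.

Thus (13) is always positive. The classification follows from (F1) and (11), with $r_*=8R_8/9$. ∎

## 4. Critical points of the volume

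From now on $n\ge9$. By (3), the critical points of $v$ are the solutions of $\Psi=1$. From (4),
$$\Psi(0)=(n-1)\lambda(0)=\frac{n^2-10n+10}{12}. \tag{15}$$
Differentiation gives $U'=(n-\ell)U+2n+(n-1)\ell$. So wherever $\Psi=1$, we have $N>0$ and
$$\Psi'=\frac{N'}N+n+(n-1)(2\ell+\ell^2). \tag{16}$$

We also need
$$L/L_0\le e^{h/12}. \tag{17}$$
Indeed, $x\rho_2\le B(x)/8\le\min(x,1)/16$. Since $\frac12-k$ is concave and increasing, $-x\rho_1\ge0.4\min(x,1)$. So $-\frac34\le\rho_1+\rho_2\le0$. This gives $|\lambda|\le n/12$, and hence (17).

Put $x_1=\log(5/2)=0.91629\ldots$. We treat three ranges of $x$.

### 4.1. On $(0,2/n]$, $\Psi=1$ implies $\Psi'>0$

By (7), $\rho_2'\ge-x/(360b^3)\ge-x/250$. Using (7), (9) and $\rho_1'\ge0$, we get
$$\lambda+\frac{\lambda'}n\ge n\Big(\frac1{12}-\frac h{360}-\frac{h^2}{720}\Big)-\frac34+\frac h{2n}-\frac{3h^2}{16n^2}-\frac h{250n^2}.$$
For fixed $h\in(0,2]$, the right side increases with $n\ge9$. At $n=9$ it equals
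$$h\Big(\frac{11}{360}-\frac{2h}{135}-\frac1{20250}\Big)>0 .$$
Since $\lambda(0)>0$, the function $e^{nx}\lambda$ is positive and increasing on $[0,2/n]$. Therefore $e^{nx}N$ is nondecreasing there, that is, $N'+nN\ge0$. The claim follows from (16).

### 4.2. On $[2/n,x_1]$, $\Psi>1$

For $x\le1/2$, the inequality $B(nx)\ge B(9x)$, together with (8) and (9), gives
$$\frac\lambda x\ge\frac12-\frac{3x}{16}-\frac{81x}{80+108x^2}.$$
The right side decreases on $[0,1/2]$. It exceeds $0.11$ at $3/8$ and $0.027$ at $1/2$.

On $[1/2,x_1]$, consider
$$f(x)=\frac{xk(x)}{S(x/2)}=\frac{e^{-x}(1-e^{-x})^2}{x(1+e^{-x})}.$$
It is log-concave there, since $(\log f)''<(1-2S(x/2))/x^2<0$. It exceeds $0.112$ at both endpoints. By (4) and (10),
$$x^2\lambda\ge S(x/2)(f-a)\ge0.93\big(0.112-\tfrac19\big)>0.0008 .$$

Thus $\lambda>0$ on $[0,x_1]$. On this interval it follows that
$$N\ge\lambda,\qquad L\ge L_0,\qquad J\ge L_0(E_*-E). \tag{18}$$
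For $2/n\le x\le x_1$, (17) and (18) give
$$\Psi\ge\lambda\,(L_0/L)^2\big((n+1)e^h-2\big)\ge n\lambda e^{5h/6}=\frac\lambda x\,he^{5h/6}.$$
This exceeds 1 in each of the following cases.

- If $x\le3/8$, it is at least $0.22e^{5/3}>1$.
- If $3/8\le x\le1/2$, it is at least $0.027\cdot\frac{27}8e^{45/16}>1$.
- If $x\ge1/2$, it is at least $0.0072\,x^{-2}e^{15x/2}\ge0.0288e^{15/4}>1$.

### 4.3. On $[x_1,\infty)$, $\Psi=1$ implies $\Psi'<0$

Here $\lambda$ changes sign, so we pass to a positive kernel. Put
$$K=x\lambda+e^{-x}-e^{-x/b},\qquad P=\operatorname{Exp}(K/x).$$
Then $1+\hat N=(1+\hat P)(z+1)/(z+1/b)$. Hence
$$N=P-\varepsilon e^{-x/b}-\varepsilon e^{-x/b}*P,\qquad N'+N/b=P'+P. \tag{19}$$
Set $W=e^{2x/b}K$ and $M=e^{2x/b}P=\operatorname{Exp}(W/x)$. Then $W(0)=0$ and
$$xM=W+W*M. \tag{20}$$
With $\delta=2\varepsilon\le1/4$ and $\sigma(x)=1/(1+e^{-x})$, formula (4) gives
$$
\begin{aligned}
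W&=\frac{e^{\delta h}}{e^h-1}+\frac1{1-e^{-x/b}}-\frac{e^{\delta x}}{\sinh x}\\
&=\sigma(x)-d(x)-\frac{e^{\delta x}-1}{\sinh x}+\frac{e^{\delta h}}{e^h-1}.
\end{aligned}\tag{21}
$$

**Lemma 6.** Put $p(x)=0.27+a/x^2$ and $w(x)=\sigma(x)-a/x-2.31a$. For all $x>0$,
$$0\le W'\le p,\qquad W\ge w .$$
Moreover, $W\le\sigma$ on $[x_1,\infty)$, and $W(x_1)\le\frac57-2a$.

*Proof.* Differentiating (21) gives
$$x^2W'=S(x)g(x)-bS\Big(\frac x{2b}\Big)-aS(h/2)G(h), \tag{22}$$
where
$$g(x)=e^{\delta x}(\cosh x-\delta\sinh x),\qquad G(h)=(1-\delta)e^{\delta h}+\delta e^{-(1-\delta)h}.$$
Both functions equal 1 at zero, and
$$g'=(1-\delta^2)e^{\delta x}\sinh x,\qquad \frac{dG}{dh}=\delta(1-\delta)e^{\delta h}(1-e^{-h})\le4\delta(1-\delta)\sinh\frac h4 .$$

*Lower bound for $W'$.* We have
$$g\ge1+\tfrac{15}{16}(\cosh x-1)=\cosh^2\tfrac x2+\tfrac78\sinh^2\tfrac x2 .$$
Put $\alpha=7a/32$. Since $S(x)\cosh^2\frac x2=S(x/2)\ge\operatorname{sech}^2\frac x2$, (22) gives
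$$x^2W'\ge a\Big[(1+\alpha h^2)\operatorname{sech}^2\tfrac x2-S(h/2)G(h)\Big].$$
Next,
$$\frac{\delta(1-\delta)}2=\frac{n-3}{(n-1)^2}\le\alpha+\frac9{128}.$$
This is checked directly for $n=9,10,11$. For $n\ge12$ it holds because the left side is at most $a$. Integrating the bound on $dG/dh$, we obtain
$$G\le1+\frac{\delta(1-\delta)h^2}{2S(h/8)}\le\frac{(1+\alpha h^2)(1+\frac{h^2}{16})(1+\frac{h^2}{128})}{S(h/8)}\le\frac{(1+\alpha h^2)\cosh^2\frac h4\cosh\frac h8}{S(h/8)} .$$
Now $S(h/8)=S(h/2)\cosh^2\frac h4\cosh^2\frac h8$. So $S(h/2)G\le(1+\alpha h^2)/\cosh\frac h8$. Since $\cosh\frac h8\ge\cosh x\ge\cosh^2\frac x2$, we conclude that $W'\ge0$.

*Upper bound for $W'$.* We have $\sinh\delta x\le4\delta\sinh\frac x4\le\frac54\delta^2+\frac{16}5\sinh^2\frac x4$. Hence
$$
\begin{aligned}
(1-\delta^2)e^{\delta x}\le e^{\delta x}-\delta^2&\le\tfrac1{64}+\cosh\tfrac x4+\tfrac85\big(\cosh\tfrac x2-1\big)\\
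&\le\tfrac23+\tfrac{x^2}{15}+\tfrac7{20}\cosh x .
\end{aligned}
$$
The last inequality holds coefficient by coefficient. Also $(1/S)'\ge(\frac23+\frac{x^2}{15})\sinh x$. Multiplying the display by $\sinh x$ and integrating gives $g\le1/S+\frac7{40}\sinh^2x$. By (22),
$$x^2W'\le1+\frac7{40}x^2-b+\frac{x^2}{12b}\le a+0.27x^2 .$$

*Lower bound for $W$.* By convexity in $\delta$, and since $\delta\le9a/4$,
$$\frac{e^{\delta x}-1}{\sinh x}\le\frac{4\delta(e^{x/4}-1)}{\sinh x}\le\frac{18a}{\sum_{j=-4}^3e^{jx/4}} .$$
The sum is at least $7+\frac78x^2+e^{-x}$. This is at least $8-x+\frac{29}{24}x^2\ge8-\frac6{29}$ for $x\le1$, and at least $7.875$ for $x\ge1$. So the quotient is at most $2.31a$. Now (10) and (21) give $W\ge w$.

*Upper bounds for $W$.* Let $x\ge x_1$. Then $d\ge e^{-x}-e^{-x/b}\ge axe^{-9x/8}$, and
$$\frac{e^{\delta h}}{e^h-1}\le1.001\,e^{-(n-9/4)x}\le0.06\,ae^{-9x/8}.$$
Here we used $ne^{-(n-27/8)x}\le9(2/5)^{45/8}<0.053$. Therefore
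$$W\le\sigma-0.85\,ae^{-9x/8}-\frac{2ax}{\sinh x}.$$
At $x_1$ we have $\sigma=5/7$, and the two subtracted terms exceed $0.3a$ and $1.7a$. ∎

**Lemma 7.** For $x\ge x_1$ we have $P'+P\le-aP/4$. Moreover, $N<0$ for all large $x$.

*Proof.* By Lemma 6, $M\ge0$. Differentiating (20) gives
$$(xM)'=W'+W'*M\ge0 . \tag{23}$$
The function $w$ is increasing and concave, and $w(x_1)>1/3$. Fix $x\ge x_1$ and put $C=C(x)=xp(x)/w(x)$. We claim that
$$(2s-x)W'(s)\le C\,W(s)\qquad(0\le s\le x). \tag{24}$$

This is clear for $s\le x/2$. Otherwise put $r=x/s\in[1,2]$. Since $0.27xs\ge0.135x_1^2>a$, we have $sp(s)\le xp(x)$. By concavity,
$$\sigma(s)-\tfrac12\ge\big(\sigma(x)-\tfrac12\big)/r\ge(2-r)\big(\sigma(x)-\tfrac12\big).$$
Hence
$$w(s)-(2-r)w(x)\ge(r-1)\Big(\frac12-2.31a-\frac{2a}x\Big)\ge0,$$
because $2.31+2/x_1<4.5$. Thus
$$(2s-x)W'(s)\le(2-r)\,sp(s)\le(2-r)\,Cw(x)\le Cw(s)\le CW(s),$$
which proves (24).

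Rewrite (24) as $xW'(s)\le CW(s)+2(x-s)W'(s)$. Insert this in (23), and use (20) and the monotonicity of $xM$:
$$x(xM)'\le C\,xM+2\int_0^xW'(s)(x-s)M(x-s)\,ds\le\big(C+2W(x)\big)\,xM .$$
Therefore
$$xM'/M\le C+2W-1 . \tag{25}$$

We next prove that
$$C+2W-1\le(1+7a/4)\,x\qquad(x\ge x_1). \tag{26}$$
Put $x_2=\log4$. For fixed $x$, the explicit expression $C(x)$ is convex in $a\in[0,1/9]$. Evaluation gives these upper bounds:

| | $a=0$ | $a=1/9$ | all $a\in[0,1/9]$ |
|---|---|---|---|
| $C(x_1)$ | $0.35$ | $1.10$ | $0.47+5.7a$ |
| $C(x_2)$ | $0.47$ | $0.99$ | $0.47+4.7a$ |

Since $xp$ is convex in $x$ and $w$ is concave, $C\le0.47+5.7a$ on all of $[x_1,x_2]$. On this interval $2W'\le2p(x_1)<1$. So Lemma 6 gives
$$C+2W-1\le0.9+1.7a+(x-x_1)\le(1+7a/4)\,x .$$
For $x\ge x_2$, both $p/w$ and $(2\sigma-1)/x$ decrease. So
$$\frac{C+2W-1}x\le\frac{0.47+4.7a+0.6}{\log4}\le0.78+3.4a\le1+\frac{7a}4 .$$
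This proves (26). Since $2/b\ge2+2a$, we get
$$P'/P=M'/M-2/b\le-1-a/4 .$$

Finally, (25) gives $\limsup_{x\to\infty}M'/M\le0.27/(1-2.31a)<1/2$. By (19),
$$e^{x/b}N\le e^{-x/b}M-\varepsilon\longrightarrow-\varepsilon .\qquad∎$$

Now suppose that $\Psi(x)=1$ with $x\ge x_1$. Then $h>8.24$. By (18), $J(x)\ge J(x_1)\ge0.999L_0E_*$. With (17), this gives
$$\ell=1/U\le1.002\,ae^{-11h/12},\qquad nN=n\ell L/L_0\le1.002\,e^{-5h/6}.$$
In particular $(n-1)(2\ell+\ell^2)<1$. Also
$$P\ge K/x\ge e^{-h/4}/(3x),$$
because $W>1/3$ and $2x/b\le h/4$. By (16), (19) and Lemma 7,
$$N\Psi'\le P'+P+nN\le-\frac{e^{-h/4}}{12h}+1.002\,e^{-5h/6}<0 .$$
The last step holds because $12.03\,he^{-7h/12}<0.82$ for $h\ge8.24$. This proves the claim of §4.3.

**Proof of Theorem 3(2).** By (15), $\Psi(0)<1$ for $n=9,10$, and $\Psi(0)>1$ for $n\ge11$. By §§4.1–4.2, the equation $\Psi=1$ has exactly one solution in $(0,x_1]$ in the first case, and none in the second.

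By Lemma 7, $\Psi<0$ for large $x$. Since $\Psi(x_1)>1$, §4.3 gives exactly one solution in $(x_1,\infty)$. At every solution $\Psi'\ne0$, so (3) completes the proof. ∎

## 5. Proof of Theorem 2

Form a curve of competitors from three pieces, in this order:

1. the cylinders, with radius decreasing from $\infty$ to $r_0$;
2. the unduloids, with $x$ increasing from 0 to $\infty$;
3. the half-balls, with radius decreasing from 1 to 0.

By (F1) and (F2), this curve contains every minimizer. By (1) and Proposition 4, volume and perimeter are continuous at the two junctions.

The identity $d\log\operatorname{Per}=m\,d\log v$ holds along the whole curve. Here $m=(n-1)/n$ on the cylinders and $m=n/(n+1)$ on the half-balls. By (2) and Proposition 4, $m$ increases continuously and strictly between these values along the unduloids.

If two points $s<t$ of the curve have the same volume $\bar v$, integration by parts gives Maxwell's rule:
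$$\log\frac{\operatorname{Per}(t)}{\operatorname{Per}(s)}=-\int_s^t\log\frac v{\bar v}\,dm . \tag{27}$$

Suppose $v$ increases immediately after $s$. Let $t$ be the next point with the same volume, which exists because $v\to0$ at the end of the curve. By (27), $\operatorname{Per}(t)<\operatorname{Per}(s)$. Similarly, if $v$ increases immediately before $t$, then the last earlier point with the same volume has smaller perimeter.

So every minimizer lies in the interior of a maximal arc on which $v$ decreases. By Theorem 3(2), these arcs are, in order:

- for $n=9,10$: the cylinders, one arc of unduloids, and the half-balls;
- for $n\ge11$: the cylinders continued by an initial arc of unduloids, and the half-balls.

Each arc contains at most one point of any given volume.

Fix a volume $\bar v$. By continuity, an arc that does not minimize at $\bar v$ does not minimize at nearby volumes. Among the arcs that do minimize at $\bar v$, earlier arcs have strictly smaller slope $m$. So only the earliest of them minimizes just above $\bar v$, and only the latest just below. Ties are therefore isolated. As the volume increases, the minimizing arc changes only at a tie, and at each tie it moves to an earlier arc.

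For small volumes the curve contains only half-balls, and for large volumes only cylinders. Consider the volume $\omega_{n+1}/2$. The half-ball of radius 1 is an endpoint of its arc, so it does not minimize. By (11) it is strictly better than the cylinder. The minimizer at this volume is therefore an unduloid, and there is no tie.

For $n=9,10$, all three arcs thus occur, with exactly two ties $v_1<\omega_{n+1}/2<v_2$. The minimizing cylinder at $v_2$ is interior to its arc, so $v_2>v_0$.

For $n\ge11$ there is exactly one tie, at some $v_1<\omega_{n+1}/2$. Above it the unique minimizer lies on the first arc. It is an unduloid for $v<v_0$ and a cylinder for $v\ge v_0$. This gives the theorem with $v_2=v_0$. ∎

## References

[ACT] F. Agostinho, S. Correia, H. Tavares, *Classification and stability of positive solutions to the NLS equation on the $\mathcal T$-metric graph*, arXiv:2306.13521.

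[At] M. Athanassenas, *A variational problem for constant mean curvature surfaces with free boundary*, J. Reine Angew. Math. 377 (1987).

[Br] R. Bruera, *On the shape of minimizers for the periodic nonlocal perimeter in $\mathbb R^2$*, arXiv:2602.18215.

[H1] D. Hartley, *Stability of near cylindrical stationary solutions to weighted-volume preserving curvature flows*, J. Geom. Anal. 26 (2016).

[H2] D. Hartley, *On the existence of stable unduloids of dimension eight*, arXiv:1810.05942.

[KM] M. Koiso, U. Miyamoto, *Stability of hypersurfaces with constant mean curvature trapped between two parallel hyperplanes*, arXiv:1905.01705.

[LXX] H. Li, Y. Xia, C. Xiong, *Stability of unduloid bridges with free boundary in a Euclidean slab*, Sci. China Math. 61 (2018).

[MM] U. Miyamoto, K. Maeda, *Liquid bridges and black strings in higher dimensions*, arXiv:0803.3037.

[PR] R. Pedrosa, M. Ritoré, *Isoperimetric domains in the Riemannian product of a circle with a simply connected space form and applications to free boundary problems*, Indiana Univ. Math. J. 48 (1999).

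[Pr] A. Prékopa, *On logarithmic concave measures and functions*, Acta Sci. Math. (Szeged) 34 (1973).

[SH] F. W. Steutel, K. van Harn, *Infinite Divisibility of Probability Distributions on the Real Line*, Marcel Dekker, 2004.

[Vo] T. I. Vogel, *Stability of a liquid drop trapped between two parallel planes*, SIAM J. Appl. Math. 47 (1987).
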